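\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\QED}{\hfill{\bf Q.E.D.}\medskip}

\title{\Large\bf Existence of quaternionic K\"ahler metrics\\
on compact quaternionic manifolds of negative type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a quaternionic analogue of the Aubin--Yau theorem. A compact
quaternionic manifold of dimension $4n\ge8$ has a compatible quaternionic
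K\"ahler metric of negative scalar curvature if and only if two conditions
hold: the hermitian part of the Ricci tensor of some volume-preserving
quaternionic connection is negative, and the twistor space has no holomorphic
contravariant tensor fields. The metric is unique up to scale. It follows that
a compact QKT manifold whose torsion is small compared with its negative scalar
curvature carries a quaternionic K\"ahler metric. Balanced QKT manifolds of
dimensions 8 and 12 show that the second condition cannot be omitted.
\\[4mm]{\bf Running title:} Quaternionic manifolds of negative type
\\[4mm]{\bf Keywords.} Quaternionic K\"ahler, Torsion, Twistors, Swann bundle,
Harder--Narasimhan filtration.
\end{abstract}

\section{Introduction and statement of the results}

Let $M$ be a connected manifold of dimension $4n$, where $n\ge2$ throughout.
A quaternionic structure on $M$ is a subbundle $Q\subset End(TM)$ which has
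local bases $J_1,J_2,J_3$ multiplying like $i,j,k$ and is preserved by some
torsion-free connection. We reserve the name quaternionic connection for these
torsion-free connections. A metric is $Q$-hermitian if the $J_\alpha$ are
orthogonal. It is a compatible quaternionic K\"ahler (QK) metric if, in
addition, its Levi-Civita connection preserves $Q$. The complex structures in
$Q$ form the twistor space $\pi:Z\to M$, a complex manifold of dimension
$2n+1$ \cite{S2}.

Supersymmetric sigma models with a Wess--Zumino term lead to a larger class of
metrics \cite{HOP}. A $Q$-hermitian metric is QKT if $Q$ is preserved by a
metric connection $\nabla^T$ whose torsion $T$ is a 3-form without
$(3,0)$-component for any $J_\alpha$. It is balanced if the torsion 1-form, the
trace of $T$ against $J_\alpha$, vanishes. Ivanov and Minchev \cite{IM} give
curvature conditions under which a compact QKT manifold is QK. They also show
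that the equation
\begin{equation}\label{ein}
\rho_\alpha(J_\alpha X,Y)+\rho_\alpha(J_\gamma X,J_\beta Y)=k\,g(X,Y),
\end{equation}
for the Ricci forms $\rho_\alpha$ and a constant $k>0$, characterizes the QKT
manifolds with a $G_1$ twistor space. Here $(\alpha,\beta,\gamma)$ is a cyclic
permutation of $(1,2,3)$.

Behind these results lies an existence problem: {\it which compact quaternionic
manifolds carry a compatible QK metric?} Such a metric solves an overdetermined
system. For non-zero scalar curvature it corresponds to a real holomorphic
contact structure on $Z$ \cite{S1,L}, and to a possibly indefinite hyperK\"ahler
metric on the Swann bundle \cite{Sw}. These correspondences restate the
problem without solving it. In the positive case only Wolf spaces should occur,
by the LeBrun--Salamon conjecture, proofs of which have recently been announced
\cite{OA,HLW}. The quaternionic Monge--Amp\`ere equations of \cite{AV,Al}
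prescribe a volume form, and their solutions generally have torsion. In the
negative case, infinitesimal rigidity \cite{Ho} and stability (see \cite{SS})
are known for manifolds which already have a QK metric. We know of no earlier
theorem that produces such a metric from a curvature inequality.

The purpose of this article is to prove one. Each volume form $\nu$ is preserved
by a unique quaternionic connection $\nabla^\nu$ \cite{AM}.

\medskip\noindent{\bf Definition.} {\em $(M,Q)$ is of {\bf negative type} if,
for some $\nu$, the Ricci tensor of $\nabla^\nu$ satisfies
$Ric(X,X)+\sum_\alpha Ric(J_\alpha X,J_\alpha X)<0$ for all $X\ne0$.}
\medskip

This condition plays the role of $c_1<0$ in K\"ahler geometry. Our main result
is the following, where $TZ$ is the holomorphic tangent bundle.

\begin{thm}\label{main}
For a compact quaternionic manifold $(M,Q)$ of dimension $4n\ge8$ the following
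conditions are equivalent.
\begin{itemize}
\item[a)] $M$ has a compatible QK metric of negative scalar curvature.
\item[b)] There are a quaternionic connection on $M$ and a hermitian metric on
$TZ$ whose Chern curvature $F$ satisfies
$$iF(X,J_1X)+iF(J_2X,J_3X)<0$$
at every point $J_1\in Z$, for every non-zero horizontal vector $X$.
\item[c)] $M$ is of negative type and $H^0(Z,TZ^{\otimes p})=0$ for all $p\ge1$.
\end{itemize}
The metric in a) is unique up to a constant factor.
\end{thm}

Thus the open condition b) forces a reduction of Riemannian holonomy to
$Sp(n)Sp(1)$. The obstruction in c) has a geometric meaning.

\begin{thm}\label{alt}
A compact quaternionic manifold of negative type has exactly one of the
following properties.
\begin{itemize}
\item[i)] It has a compatible QK metric of negative scalar curvature.
\item[ii)] Its twistor space has a possibly singular holomorphic foliation
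$0\ne\cF\subsetneq TZ$ which is invariant under the real structure and has
non-positive degree on the twistor lines.
\end{itemize}
\end{thm}

For manifolds with torsion we obtain

\begin{thm}\label{qkt}
\begin{itemize}
\item[a)] For each $n\ge2$ there is $\varepsilon(n)>0$ such that every compact
QKT manifold of dimension $4n$ with
$$Scal^g\le-1,\qquad |T|+|\nabla^TT|+|\nabla^T\nabla^TT|\le\varepsilon(n)$$
has a QK metric compatible with the same quaternionic structure.
\item[b)] A compact balanced QKT manifold satisfying (\ref{ein}) with $k<0$ has
$T=0$ if and only if $H^0(Z,TZ^{\otimes p})=0$ for all $p\ge1$.
\item[c)] In dimensions 8 and 12 there are compact balanced QKT manifolds which
satisfy (\ref{ein}) with $k<0$ and have no compatible QK metric.
\end{itemize}
\end{thm}

Part a) requires no bound on sectional curvature, diameter or volume. The
theorems do not decide whether every compact QK manifold of negative scalar
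curvature is locally symmetric.

We obtain the contact distribution from the Harder--Narasimhan filtration of
$TZ$. The main step is Theorem~\ref{int}: for a suitable Gauduchon metric on
$Z$, the Harder--Narasimhan slopes of every holomorphic bundle are integers.
Several earlier ideas enter. The HKT potentials $\mu^{-s}$ are due to Poon and
Swann \cite{PS}. The use of the second Chern class follows Verbitsky's work on
hyperholomorphic bundles \cite{V1}, and our closed form is built like those in
\cite{V2,GV}. The analytic input is a theorem of Li, Zhang and Zhang \cite{LZZ}.
Obtaining foliations from slope inequalities goes back to Miyaoka \cite{Mi}.

\section{QKT manifolds and the Swann bundle}

The Ricci forms of a connection preserving $Q$, with curvature $R$, are
$\rho_\alpha=-\frac12\tr(J_\alpha R)$. The $sp(1)$-component of $R$ is
$\frac1{2n}\sum\rho_\alpha J_\alpha$, so they depend only on the induced
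connection on $Q$. For $\nabla^\nu$, the curvature decomposition of \cite{AM}
gives
\begin{equation}\label{r}
\begin{split}
r(X,X)&:=\rho_1(J_1X,X)+\rho_1(J_3X,J_2X)\\
&=\frac{n}{2(n+2)}\sum_{a=0}^3Ric(J_aX,J_aX),
\end{split}
\end{equation}
where $J_0=id$. Negative type means that the $Q$-hermitian form $r$ is negative
definite for some $\nu$.

On a QKT manifold there is a quaternionic connection $\nabla^q=\nabla^T+\xi$
which agrees with $\nabla^T$ on $Q$. The tensor $\xi$ is a universal linear
function of $T$, and its trace is a multiple of the torsion 1-form
\cite[Section 5]{PS}. In the balanced case we therefore have
$\nabla^q=\nabla^\nu$ for $\nu=\vol_g$, and (\ref{ein}) reads $r=kg$.

Put $m=n+1$. We use the following standard facts about the Swann bundle
\cite{S2,PPS,Hi,CH}.

\begin{itemize}
\item[(S1)] It is a principal ${\bf H}^*/\{\pm1\}$-bundle $U\to M$ with a
hypercomplex structure $J_1,J_2,J_3$, whose span projects onto $Q$. Let $D$ be
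the Obata connection. The action preserves $D$ and rotates the $J_\alpha$. It is
generated by the fields $J_ae$, where the dilation field $e$ satisfies $De=id$.

\item[(S2)] Equip $U$ with the complex structure $J_1$. It has a non-zero
parallel $(2m,0)$-form $\Theta$ with $J_2\Theta=\bar\Theta$, and
$Z=U/{\bf C}^*$. Holomorphic functions of degree 2 on $U$ are the sections of a
line bundle $L$ on $Z$. This bundle has degree 2 on the twistor lines, and
$L^m=\det TZ$. The action of $j$ induces the real structure $\tau$ of $Z$, and
$\tau^*\bar L\cong L$.

\item[(S3)] A quaternionic connection defines a horizontal distribution
$\cH\subset TU$, invariant under ${\bf H}^*$ and under the $J_\alpha$. Positive
volume forms $\nu$ on $M$ correspond to $Sp(1)$-invariant functions
$\mu=\exp\ell$ on $U$ with $d\ell(e)=2$, by
$$\nu=const\cdot\mu^{-2m}\,
\iota_e\iota_{J_1e}\iota_{J_2e}\iota_{J_3e}(\Theta\wedge\bar\Theta).$$
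For $\nabla^\nu$ one has $\cH=\bigcap_a\ker(d\ell\circ J_a)$. The form
$\omega_0=dd^c\ell$, where $dd^c=2i\partial\bar\partial$, is the curvature form
$iF$ of the metric $\mu^{-2}$ on $L$. On $\cH$ it equals $-\rho_1/n$.
\end{itemize}

For a real $(1,1)$-form $\beta$ and a function $\varphi$ on $U$, define the
$Q$-hermitian forms
\begin{align*}
\beta^+(X,X)&=\tfrac14\bigl(\beta(X,J_1X)+\beta(J_2X,J_3X)\bigr),\\
B_\varphi(X,X)&=(dd^c\varphi)^+(X,X)
=\tfrac14\textstyle\sum_a Dd\varphi(J_aX,J_aX).
\end{align*}
Put $g_V(X,X)=\frac14\sum_ad\ell(J_aX)^2$, and let $g_H$ be the pull-back of
$-r/4n$.

\begin{lem}\label{hess}
We have $B_\ell=g_V-g_H$ and $B_{\mu^t}=t\mu^t\bigl((t+1)g_V-g_H\bigr)$ for all
real $t$.
\end{lem}
\pf The functions $d\ell(J_ae)$ are constant, so
$Dd\ell(X,J_ae)=-d\ell(J_aX)$. Hence the vertical space is $B_\ell$-orthogonal
to $\cH$, and $B_\ell(e,e)=\frac14(-2+6)=1$. On $\cH$ we have $B_\ell=r/4n$ by
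(S3) and (\ref{r}). The second formula follows by the chain rule. \QED

\begin{lem}\label{uniq}
Let $\nu,\nu'$ be volume forms on a compact $M$, with tensors $r,r'$. Then
$r'\le r$ at some point. If $r,r'<0$ and $\nu=\vol_{-r}$, $\nu'=\vol_{-r'}$,
then $\nu=\nu'$ and $r=r'$.
\end{lem}
\pf At a maximum of the function $\ell'-\ell$ on $M$, the two horizontal
distributions coincide and $B_{\ell'}\le B_\ell$. This gives $r'\le r$ there.
Under the additional assumptions we get $\nu'\ge\nu$ at that point. Since
$\nu'/\nu=(\mu/\mu')^{2m}$, it follows that $\ell'\le\ell$ everywhere. Now
exchange $\nu$ and $\nu'$. \QED

Multiplying $\nu$ by a constant does not change $r$. Hence a compact $M$ has, up
to scale, at most one compatible balanced QKT metric satisfying (\ref{ein})
with $k<0$. This applies in particular to QK metrics of negative scalar
curvature.

\begin{lem}\label{par}
A holomorphic 2-form $\sigma$ on $U$ with $\mathcal L_e\sigma=2\sigma$ is
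$D$-parallel.
\end{lem}
\pf From $De=id$ we get $R^D(X,Y)J_ae=0$. By the Bianchi identity,
$P(X,Y)=R^D(J_ae,X)Y$ is symmetric, and so it is ${\bf H}$-linear in both
variables. Then $J_1J_2P(X,Y)=P(J_1X,J_2Y)=J_2J_1P(X,Y)$, whence $P=0$. Thus
$R^D(V,\cdot)=0$ for vertical $V$.

In particular $D$ is flat along each fibre, which is a complex surface covered
by ${\bf C}^2\setminus\{0\}$. The assumptions say that $D_e\sigma=0$ and
$D^{0,1}\sigma=0$. In a parallel frame over ${\bf C}^2\setminus\{0\}$ the
coefficients of $\sigma$ are holomorphic and dilation invariant. They are
constant by the Hartogs theorem. So $D_V\sigma=0$ for vertical $V$.

For $V=J_2e$ and a field $Y$ of type $(0,1)$ we now obtain
$$0=R^D(Y,V)\sigma=-D_{[Y,V]}\sigma
=-D_{J_2Y}\sigma+D_{D_VY}\sigma=-D_{J_2Y}\sigma .$$
Every vector of type $(1,0)$ has the form $J_2Y$. \QED

\section{Curvature identities on the twistor space}

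In this section and the next, $M$ is compact of negative type and $\nu$ is
chosen so that $r<0$. We identify forms on $Z$ with their pull-backs to $U$.

Let $\beta$ be a real $(1,1)$-form on $Z$. Take a $g_H$-orthonormal quaternionic
basis of $\cH$ and complete it by $e$. Then $\beta^+$ has a quaternionic
hermitian matrix
$$\begin{pmatrix}a\,id_n+A&N\\N^*&v\end{pmatrix},\qquad \tr A=0 .$$
Put $x=a+v$. The quantities $a,v,x,|A|,|N|$ are functions on $Z$, and
$\beta=v\,\omega_0$ along each twistor line. For $\omega_0$ itself,
Lemma~\ref{hess} gives $a=-1$, $v=1$, and $x,A,N$ vanish.

For a hermitian holomorphic bundle with Chern curvature $F$ we use the same
notation for $\cR=2iF$. In that case $a,v,x$ are hermitian endomorphisms.

\begin{pro}\label{iden}
There is a smooth probability measure $dV$ on $Z$, the product of a positive
measure on $M$ with the measures $\omega_0/4\pi$ on the twistor lines, such that
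\begin{equation}\label{lin}
\int_Z x\,dV=0
\end{equation}
for every closed real $(1,1)$-form, and
\begin{equation}\label{quad}
n(n-1)\int_Z\tr(ax)\,dV=\int_Z\bigl(|A|^2+(n-1)|N|^2\bigr)\,dV
\end{equation}
for every hermitian holomorphic bundle.
\end{pro}
\pf For a $Q$-hermitian form $b$ on $U$, let
$\Omega_b=b(J_2\cdot,\cdot)+ib(J_3\cdot,\cdot)$. This is a $(2,0)$-form. Set
$$s=\frac{m}{m-2},\qquad\varphi=\mu^{-s},\qquad
\gamma=g_H+\frac2{n-1}\,g_V,\qquad
\Xi=\Theta\wedge\bar\Omega_{B_\varphi}^{\,m-2}.$$
Lemma~\ref{hess} gives $B_\varphi=s\varphi\gamma$, which is positive definite.
The form $\Theta$ has degree $2m$ under dilations, so the choice of $s$ makes
$\Xi$ dilation invariant. It descends to the compact quotient $\hat U$ of $U$ by
the powers of one non-trivial dilation.

The $(0,2)$-part of $\eta=-d(d\varphi\circ J_2)$ is $\bar\Omega_{B_\varphi}$.
Since $d\Theta=0$ and $m\ge3$,
\begin{equation}\label{ex}
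\Xi=\Theta\wedge\eta^{m-2}
=-d\bigl(\Theta\wedge(d\varphi\circ J_2)\wedge\eta^{m-3}\bigr).
\end{equation}
This primitive also descends to $\hat U$.

Let a unit quaternion $q$ act pointwise on forms through the $J_\alpha$. Then
$q\Xi$ is the form constructed in the same way from the rotated basis
$qJ_\alpha q^{-1}$, the parallel form $q\Theta$ and the same function $\varphi$.
By (\ref{ex}) it has a primitive on $\hat U$ which depends smoothly on $q$. So
all its derivatives with respect to $q$ are exact. The derivation $\delta$
defined by $\delta\alpha=\alpha\circ J_2$ on $(1,0)$-forms and by $\delta=0$ on
$(0,1)$-forms is the action of $\frac12(J_2-iJ_3)\in sp(1)\otimes{\bf C}$. Hence
$\delta^2\Xi$ is exact. As $\delta$ annihilates forms of top degree, every closed
4-form $\chi$ on $\hat U$ satisfies
\begin{equation}\label{st}
\int_{\hat U}\delta^2\chi\wedge\Xi=\int_{\hat U}\chi\wedge\delta^2\Xi=0 .
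\end{equation}

We compute the integrand. Evaluating on vectors of type $(0,1)$ gives
$\delta\beta=2i\bar\Omega_{\beta^+}$ for a real $(1,1)$-form $\beta$, and
$\delta^2\beta=0$. Thus $\delta^2(\beta\wedge\beta)=-8\bar\Omega_{\beta^+}^2$.
Diagonalize $\beta^+$ with respect to $\gamma$, with eigenvalues
$\lambda_1,\dots,\lambda_m$. We find
$$\delta^2(\beta\wedge\beta)\wedge\Xi
=const\cdot\mathcal Q(\beta)\,\varphi^{m-2}\,\Theta\wedge\bar\Omega_\gamma^m,$$
where the constant is non-zero and
\begin{align*}
\mathcal Q(\beta)&=\Bigl(\sum\lambda_j\Bigr)^2-\sum\lambda_j^2\\
&=\Bigl(na+\frac{n-1}2v\Bigr)^2-na^2-|A|^2-(n-1)|N|^2
-\Bigl(\frac{n-1}2v\Bigr)^2\\
&=n(n-1)\,ax-|A|^2-(n-1)|N|^2 .
\end{align*}
Up to a constant, $\Theta\wedge\bar\Omega_\gamma^m$ is the geometric mean of the
volume forms $\Theta\wedge\bar\Theta$ and $\vol_\gamma$. Therefore
$\varphi^{m-2}\Theta\wedge\bar\Omega_\gamma^m$ defines an ${\bf H}^*$-invariant
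positive measure on $\hat U$. Its normalized push-forward to $Z$ is $dV$.

For a bundle, write $\cR=\sum\beta_jE_j$ at a point, in an orthonormal basis
$E_j$ of hermitian endomorphisms. The closed form $\chi=\tr(\cR\wedge\cR)$ equals
$\sum\beta_j\wedge\beta_j$, and (\ref{st}) gives (\ref{quad}). The polarization
of $\mathcal Q$ takes the value $-\frac12n(n-1)x$ on the pair
$(\beta,\omega_0)$. So $\chi=\beta\wedge\omega_0$ gives (\ref{lin}). \QED

For a coherent sheaf $\cF$ on $Z$, let $\deg\cF$ be the degree of $\det\cF$ on a
twistor line, and let $\kappa(\cF)=\deg\cF/\rk\cF$. For a line bundle, the mean
value of $v$ over each twistor line equals its degree.

Recall that a hermitian metric $\omega$ is Gauduchon if
$\int\Lambda_\omega(dd^c\psi)\vol_\omega=0$ for all functions $\psi$. We
normalize the $\omega$-degree of a line bundle as
$\int\Lambda_\omega\cR\,\vol_\omega$.

\begin{pro}\label{gaud}
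There are Gauduchon metrics $\omega,\omega'$ on $Z$ and a smooth function
$w:M\to(0,1)$ such that, for all real $(1,1)$-forms $\beta$,
$$\Lambda_\omega\beta=\frac xw-v,\qquad\vol_\omega=w\,dV,\qquad
\Lambda_{\omega'}\beta\,\vol_{\omega'}=x\,dV .$$
Every coherent sheaf $\cF$ has $\omega'$-degree zero and $\omega$-degree
$-V_0\deg\cF$, where $V_0=\int\vol_\omega$.
\end{pro}
\pf Let $\omega_H$ be the horizontal K\"ahler form of $g_H$, and let $\omega_V$
be the vertical part of $\omega_0$. For positive functions $\lambda,t$ on $M$,
the metric $\lambda(4n\,\omega_H+t^{-1}\omega_V)$ has
$$\Lambda\beta=\lambda^{-1}(a+tv),\qquad\vol=\lambda^{2n+1}t^{-1}u\,dV,$$
where $u$ is a fixed positive function on $M$. For $\omega'$ take $t=1$ and
$\lambda^{2n}u=1$. For $\omega$ let $w$ be the unique root in $(0,1)$ of
$uw^{2n}=1-w$, and take $\lambda=w$, $t=1-w$. The root is simple, so $w$ is
smooth.

The Gauduchon property and the two degrees follow from (\ref{lin}), because $w$
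is constant along twistor lines. \QED

Write $K=\Lambda_\omega\cR=a+(w^{-1}-1)x$ for the mean curvature of a bundle.
Then (\ref{quad}) yields our basic inequality
\begin{equation}\label{key}
\int_Z(w^{-1}-1)|x|^2\,dV\le\int_Z\tr(Kx)\,dV .
\end{equation}

\section{Holomorphic bundles on the twistor space}

We begin with line bundles.

\begin{lem}\label{line}
A holomorphic line bundle $W$ on $Z$ with $\deg W=0$ and $\tau^*\bar W\cong W$
is defined by a homomorphism $\pi_1(M)\to\{\pm1\}$.
\end{lem}
\pf Since the $\omega$-degree is zero, $W$ has a metric with $K=0$, unique up to
scale \cite{LT}. By (\ref{key}) we have $x=0$, and hence $a=v=0$. Then
(\ref{quad}) gives $\cR^+=0$. This means that $\cR$ is invariant under $J_2$ as
well as $J_1$. From $\iota_e\cR=0$ we get $\iota_{J_ae}\cR=0$ for all $a$. Being
closed, $\cR$ is pulled back from $M$, so $\tau^*\cR=\cR$.

The induced metric on $\tau^*\bar W\cong W$ has curvature $-\tau^*\cR=-\cR$, and
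so it also has $K=0$. Uniqueness forces $\cR=0$. Thus $W$ is given by a unitary
character of $\pi_1(Z)=\pi_1(M)$. Finally $W\cong\tau^*\bar W\cong W^{-1}$, and a
holomorphically trivial unitary flat bundle has trivial character. \QED

Let $E$ be a holomorphic vector bundle on $Z$. We use three results which hold
on any compact Gauduchon manifold. We state them using
Proposition~\ref{gaud}.

\begin{itemize}
\item[(G1)] \cite{Br} There is a unique Harder--Narasimhan filtration
$0=\cF_0\subset\dots\subset\cF_l=E$. Its quotients are torsion-free and
$\omega$-semistable, and the numbers $\kappa_i=\kappa(\cF_i/\cF_{i-1})$ are
strictly increasing. We denote the ranks of the quotients by $r_i$.

\item[(G2)] \cite{Br} Let $P$ be the orthogonal projection onto a saturated
subsheaf of a hermitian bundle. For any Gauduchon metric, the degree of the
subsheaf is $\int\bigl(\tr(P\Lambda\cR)-2|\bar\partial P|^2\bigr)\vol$. The
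integral is taken off the singular set, which has complex codimension at least
two.

\item[(G3)] \cite{LZZ} There is a sequence of smooth hermitian metrics on $E$
for which the ordered eigenvalues of $K$ converge in $L^2$ to the constants
$-\kappa_i$, taken with multiplicities $r_i$. (The semistable case is in
\cite{NZ}.)
\end{itemize}

\begin{thm}\label{int}
On almost every twistor line, $\cF_i/\cF_{i-1}$ restricts to
$\mathcal O(\kappa_i)^{\oplus r_i}$. In particular, all $\kappa_i$ are integers.
\end{thm}
\pf All limits are taken along the sequence in (G3), and norms on $E$ refer to
the varying metric. Let $P_i$ be the orthogonal projection onto $\cF_i$, and put
$\Phi=\sum\kappa_i(P_i-P_{i-1})$. By (G2),
$$-V_0\deg\cF_i=\int_Z\bigl(\tr(P_iK)-2|\bar\partial P_i|^2\bigr)\vol_\omega .$$
The function $\tr(P_iK)$ is at most the sum of the $\rk\cF_i$ largest
eigenvalues of $K$. That sum tends to $-\deg\cF_i$ in $L^2$. Consequently
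\begin{equation}\label{lim1}
\|\bar\partial P_i\|_{L^2}\to0,\qquad
\int_Z\tr(P_iK)\vol_\omega\to-V_0\deg\cF_i .
\end{equation}
The three integrals $\int|K|^2$, $-\int\tr(K\Phi)$ and $\int|\Phi|^2$, taken
against $\vol_\omega$, therefore have the same limit $V_0\sum r_i\kappa_i^2$.
Hence
\begin{equation}\label{lim2}
\|K+\Phi\|_{L^2}\to0 .
\end{equation}

Next apply (G2) to the metric $\omega'$, for which all degrees vanish:
$$\int_Z\tr(P_ix)\,dV=2\int_Z|\bar\partial P_i|^2_{\omega'}\vol_{\omega'}\to0 .$$
Thus $\int\tr(\Phi x)\,dV\to0$. Writing $K=(K+\Phi)-\Phi$ in (\ref{key}), we get
$$\|x\|_{L^2}^2\le const\cdot\|K+\Phi\|_{L^2}\|x\|_{L^2}+o(1).$$
So $x\to0$ in $L^2$. Since $v=x/w-K$, it follows that
$\|v-\Phi\|_{L^2}\to0$.

Almost every twistor line avoids the singular set of the filtration, which has
real dimension at most $4n-2$. By Fubini's theorem, after passing to a
subsequence, $v-\Phi$ and all $\bar\partial P_i$ tend to zero in $L^2(C)$ for
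almost every such line $C$. By the Gauss--Codazzi equations, the curvature of
$(\cF_i/\cF_{i-1})|_C$ is $\omega_0$ times
$$(P_i-P_{i-1})\,v\,(P_i-P_{i-1})
+O\bigl(|\bar\partial P_i|^2+|\bar\partial P_{i-1}|^2\bigr).$$
This endomorphism tends to $\kappa_i\,id$ in $L^1(C)$. Hence every line
subbundle of $(\cF_i/\cF_{i-1})|_C$ has degree at most $\kappa_i$. This bundle
is a sum of $r_i$ line bundles of total degree $r_i\kappa_i$, so each of them
has degree $\kappa_i$. \QED

We apply the theorem to the tangent bundle.

\begin{pro}\label{tan}
At least one of the following holds.
\begin{itemize}
\item[i)] After replacing $M$ by a cover of degree at most two, we have
$H^0(Z,T^*Z\otimes L)\ne0$.
\item[ii)] There is a $\tau$-invariant saturated subsheaf
$0\ne\cF\subsetneq TZ$ with $\deg\cF\le0$ and $[\cF,\cF]\subset\cF$.
\end{itemize}
\end{pro}
\pf The operation $\cF\mapsto\tau^*\bar\cF$ preserves degrees. By uniqueness,
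the filtration of $TZ$ is therefore $\tau$-invariant. We have
$$\sum r_i=2n+1,\qquad\sum r_i\kappa_i=2n+2 .$$

Suppose that $\kappa_1>0$. The $\kappa_i$ are increasing integers, so $l=2$,
$(\kappa_1,r_1)=(1,2n)$ and $(\kappa_2,r_2)=(2,1)$. The double dual of
$TZ/\cF_1$ is then $L\otimes W$, with $W$ as in Lemma~\ref{line}. This gives i).

Otherwise let $\cF=\cF_j$, where $\kappa_j\le0<\kappa_{j+1}$. The Lie bracket
induces a homomorphism to $TZ/\cF$ from the image $\cS$ of $\cF\otimes\cF$ in
$TZ\otimes TZ$. Let $\cS'$ be its kernel. If this homomorphism is non-zero, then
$\kappa(\cS/\cS')\ge\kappa_{j+1}>0$.

Both $\cS$ and $\cS'$ are subbundles outside codimension two. Let $P$ and $P'$
be the corresponding projections, for the metrics induced by the sequence in
(G3). By (\ref{lim1}), $\bar\partial P\to0$ in $L^2$. Hence (G2) and
(\ref{lim2}) give
$$V_0\deg(\cS/\cS')\le\limsup\int_Z
\tr\bigl((P-P')(\Phi\otimes1+1\otimes\Phi)\bigr)\vol_\omega\le0,$$
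because $\Phi\le0$ on $\cF$. So the homomorphism vanishes and ii) holds. \QED

\section{Hermitian geometry of $(Z,h_c)$}

We now turn to condition b) of Theorem~\ref{main}. Negative type is not assumed
in this section.

Let $g$ be a $Q$-hermitian metric, let $\nabla$ be the quaternionic connection
preserving $\vol_g$, and put $S=\nabla g$. This connection splits $TZ$ as
$\cH\oplus\cV$. As in \cite{IM}, let $h_c$ be the sum of $\pi^*g$ on $\cH$ and
$c^2$ times the round metric on $\cV$.

\begin{pro}\label{pinch}
There is $c=c(n)\ge1$ such that $\nabla$ and $h_c$ satisfy condition b) whenever
$Scal^g\le-1$ and $|S|+|\nabla S|+|\nabla^2S|\le c^{-3}$.
\end{pro}
\pf Put $\epsilon=c^{-3}$. All implied constants depend only on $n$.

Consider the linear map $R\mapsto R\cdot g$ on the space of algebraic curvature
tensors with values in $gl(n,{\bf H})\oplus sp(1)$. Its kernel consists of the
curvature tensors of QK type. For the curvature $R$ of $\nabla$, the tensor
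$R\cdot g$ is the alternation of $\nabla S$. Hence $R=R_0+R_1$, where $R_0$ is
of QK type and $R_1$ is a universal linear function of $\nabla S$. In
particular $R_1$ and $\nabla R_1$ are $O(\epsilon)$. The scalar curvature $s_0$
of $R_0$ is $Scal^g+O(\epsilon)$.

By the standard decomposition of QK curvature tensors \cite{S1}, the
$sp(n)$-component of $R_0$ is a 2-form of type $(1,1)$ for every $J_\alpha$. The
Ricci forms of $R_0$ are $\frac{s_0}{4(n+2)}\,g(\cdot,J_\alpha\cdot)$.

Define a connection $\hat\nabla$ on $TZ$ as follows. On $\cV\subset\pi^*Q$ it is
the projection of $\pi^*\nabla$. On $\cH=\pi^*TM$ it is the complex linear part
of $\pi^*\nabla$. At a point $z\in Z$, for horizontal $X,Y$ and vertical $V,V'$,
its torsion is
$$\hat T(X,Y)=[R(X,Y),z],\qquad\hat T(V,X)=-\tfrac12zVX,\qquad\hat T(V,V')=0 .$$
The holomorphic structure of $TZ$ is
$\bar\partial=\hat\nabla^{0,1}+\Psi$, where
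$\Psi_{\bar Y}Y'=-\hat T(\bar Y,Y')^{1,0}$.

The 1-form $\Psi$ vanishes on vertical vectors and has two components. The
component $\cV\to\cH$ is parallel in horizontal directions and has $h_c$-norm
$O(c^{-1})$. The component $\cH\to\cV$ involves only $R_1$, since $[R_0,z]$ has
no $(1,1)$-part. This component and its horizontal derivative are
$O(c\epsilon)$.

The Chern connection is $\hat\nabla+\Gamma$, with
$\Gamma=\Psi-\Psi^*+h_c^{-1}\hat\nabla^{1,0}h_c$. The last term is linear in $S$
and also vanishes on vertical vectors. So $\Gamma(\hat T(X,Y))=0$, and for
horizontal unit vectors
\begin{align*}
F(X,Y)&=\hat R(X,Y)+(\hat\nabla_X\Gamma)_Y-(\hat\nabla_Y\Gamma)_X
+[\Gamma_X,\Gamma_Y]\\
&=\hat R(X,Y)+O(c^{-2}).
\end{align*}
Here $\hat R(X,Y)$ acts on $\cH$ as the part of $R(X,Y)$ commuting with $z$, and
on $\cV$ as the commutator with that part.

Take $z=J_1$. In the sum $R_0(X,J_1X)+R_0(J_2X,J_3X)$ the $sp(n)$-components
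cancel, leaving $-\frac{s_0}{4n(n+2)}J_1$. Therefore
$$iF(X,J_1X)+iF(J_2X,J_3X)
=\frac{s_0}{4n(n+2)}\,(id_\cH\oplus2\,id_\cV)+O(c^{-2}).$$
This is negative definite once $c$ is large enough in terms of $n$. \QED

\begin{pro}\label{bc}
On a compact quaternionic manifold, condition b) implies condition c).
\end{pro}
\pf Condition b) says that $\cR^+(X,X)<0$ on $TZ$ for all non-zero $X\in\cH$.
The same then holds on $TZ^{\otimes p}$. A holomorphic section $y$ of this
bundle satisfies
$dd^c\log|y|^2\ge-\langle\cR y,y\rangle/|y|^2$ wherever $y\ne0$. At a positive
maximum of $|y|$ the left side is non-positive, which is a contradiction. So
$y=0$.

The metric induced on $\det TZ=L^m$ gives a function $\ell'$ on $U$ with
$d\ell'(e)=2$ and $\tr\cR=2m\,dd^c\ell'$. Hence $B_{\ell'}<0$ on $\cH$. The
action of $Sp(1)$ on $U$ preserves $\cH$ and commutes with the operator $B$. So
the average $\ell$ of $\ell'$ also has $B_\ell<0$ on $\cH$.

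By (S3), $\ell$ comes from a volume form, and $B_\ell=g_V-g_H$ in the splitting
defined by that volume form. Since $B_\ell$ has $4n$ negative directions, we
conclude that $r<0$. \QED

\section{Construction of the QK metric}

A section of $T^*Z\otimes L$ need not be a contact form, and a contact form need
not give a definite metric on all of $M$. For manifolds of negative type the
maximum principle settles both points.

\begin{pro}\label{qk}
If $M$ is compact of negative type and $H^0(Z,T^*Z\otimes L)\ne0$, then $M$ has
a compatible QK metric of negative scalar curvature.
\end{pro}
\pf A non-zero section lifts to a holomorphic 1-form $\theta$ on $U$ with
$\theta(e)=0$ and $\mathcal L_e\theta=2\theta$. Then $\iota_ed\theta=2\theta$,
so $d\theta\ne0$. By Lemma~\ref{par}, $d\theta$ is parallel.

Every $(2,0)$-form can be written uniquely as $\Omega_{G_1}+i\Omega_{G_2}$, with
$G_1,G_2$ real and $Q$-hermitian. Hence $U$ carries a non-zero parallel
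$Q$-hermitian form $G$. The function $f=G(e,e)$ satisfies
$$df=2G(e,\cdot),\qquad Ddf=2G .$$
It is $Sp(1)$-invariant, has degree 2 and does not vanish identically. Changing
the sign of $G$ if necessary, we may assume that it is positive somewhere.

Choose $\mu$ with $r<0$, and let $\lambda>0$ be the maximum of $f/\mu$ on $M$.
At a point where it is attained, $f-\lambda\mu$ has a maximum. There
Lemma~\ref{hess} gives
$$2G=B_f\le\lambda B_\mu=\lambda\mu\,(2g_V-g_H).$$
So $G$ is negative definite on $\cH$ at that point. It is positive definite on
the vertical space, because $G(e,e)>0$. Being parallel, $G$ has signature
$(4,4n)$ everywhere.

If $f$ took a negative value, the same argument would give signature $(4,4n)$
for $-G$. This is impossible for $n\ge2$, so $f\ge0$. Since $G$ is
non-degenerate, $df$ has no zeros. Therefore $f>0$ everywhere.

Now $(U,G)$ is pseudo-hyperK\"ahler with Levi-Civita connection $D$, and $Sp(1)$
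acts by isometries. On the orthogonal complement of the vertical space, $-G/f$
is positive definite and ${\bf H}^*$-invariant. It descends to a $Q$-hermitian
metric $g$ on $M$. As in \cite{Sw}, the Levi-Civita connection of $g$ is the
horizontal projection of $D$ along $\{f=1\}$, so it preserves $Q$. Thus $g$ is
QK.

Finally, $\vol_G$ is a constant multiple of $\Theta\wedge\bar\Theta$. By (S3),
$f$ therefore corresponds to a constant multiple of $\vol_g$. On horizontal
vectors $B_{\log f}=-2g$. By Lemma~\ref{hess}, the tensor $r$ of $\vol_g$ is
$-8ng$, so the scalar curvature is negative. \QED

\begin{lem}\label{tens}
Let $M$ be compact of negative type. If $TZ$ has a non-zero $\tau$-invariant
subsheaf $\cF$ with $\deg\cF\le0$, then $H^0(Z,TZ^{\otimes p})\ne0$ for some
$p\ge1$.
\end{lem}
\pf Let $d=-\deg\cF$. Applying Lemma~\ref{line} to $(\det\cF)^2\otimes L^d$, we
get $(\det\cF)^{-4m}\cong(\det TZ)^{2d}$. The inclusion of $\cF$ defines a
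non-zero section of $\Lambda^{\rk\cF}TZ\otimes(\det\cF)^{-1}$. Its $4m$-th
tensor power is a section of
$(\Lambda^{\rk\cF}TZ)^{\otimes4m}\otimes(\det TZ)^{2d}$. Since $d\ge0$, this is
a subbundle of a tensor power of $TZ$. \QED

\noindent{\bf Proof of Theorems \ref{main} and \ref{alt}.} A QK metric of
negative scalar curvature has $S=0$ and can be rescaled so that $Scal^g=-1$.
Thus a) implies b) by Proposition~\ref{pinch}, and b) implies c) by
Proposition~\ref{bc}. Uniqueness follows from Lemma~\ref{uniq}.

Let $M$ be of negative type. In case i) of Proposition~\ref{tan},
Proposition~\ref{qk} gives a QK metric on a cover of degree at most two.
Normalized by $r=-g$, this metric is unique. It is therefore invariant under the
covering group and descends to $M$. Hence one of the alternatives of
Theorem~\ref{alt} holds.

By Lemma~\ref{tens}, the second alternative is incompatible with c). This proves
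that c) implies a). Since a) implies c), it also proves that the two
alternatives exclude each other. \QED

\noindent{\bf Remark 1.} By the Bochner formula, the vanishing in c) holds
whenever $Z$ has a hermitian metric with negative second Chern--Ricci curvature.

\section{QKT manifolds of negative type}

\noindent{\bf Proof of Theorem \ref{qkt} a), b).} The quaternionic connection
$\nabla$ preserving $\vol_g$ differs from $\nabla^q$ by a universal linear
function of the torsion 1-form. So $\nabla-\nabla^T$ and $S=\nabla g$ are
universal linear functions of $T$. For small $\varepsilon(n)$,
Proposition~\ref{pinch} applies, and a) follows from Theorem~\ref{main}.

In b) we have $r=kg$, so $M$ is of negative type. If the spaces
$H^0(Z,TZ^{\otimes p})$ vanish, then $M$ has a compatible QK metric of negative
scalar curvature. By Lemma~\ref{uniq} it is a constant multiple of $g$. A
$Q$-hermitian metric has at most one QKT connection \cite{Iv}, so $T=0$. The
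converse is part of Theorem~\ref{main}. \QED

\noindent{\bf Remark 2.} By Proposition~\ref{pinch}, part a) holds for every
$Q$-hermitian metric on a compact quaternionic manifold, with $S$ and $\nabla$
in place of $T$ and $\nabla^T$.

\medskip\noindent{\bf Examples.} We now prove Theorem~\ref{qkt} c). Let $m=3$ or
$m=4$. Identify ${\bf H}^m$ with the space of real linear maps
$y:{\bf R}^m\to{\bf H}$, and let $U_0$ be a connected component of the set of
injective maps. The group ${\bf H}^*$ acts by left multiplication, and
$M_0=U_0/{\bf H}^*$ is an open subset of ${\bf H}P^{m-1}$.

The group $SL(m,{\bf R})$ acts on $M_0$ by precomposition, and $Sp(1)$ acts by
right multiplication. These actions commute and preserve the quaternionic
structure. Polar decomposition gives
$$M_0=SL(3,{\bf R})\quad(m=3),\qquad M_0=SL(4,{\bf R})/SU(2)\quad(m=4).$$
Maci\'a \cite{Ma} observed earlier that $SL(3,{\bf R})$ has an invariant
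quaternionic structure. By Borel's theorem \cite{Bo}, $SL(m,{\bf R})$ has a
torsion-free cocompact lattice. The quotient $M$ of $M_0$ by such a lattice is a
compact quaternionic manifold of dimension 8 or 12.

The function $\mu=\det(y^ty)^{1/m}$ is invariant under both groups and defines a
volume form on $M$. For the invariant probability measure on the sphere,
$$\mu^{-m/2}=\int_{S^{m-1}}|y(\lambda)|^{-m}\,d\lambda .$$
The Laplacian of $|q|^{-m}$ on ${\bf H}$ is $m(m-2)|q|^{-m-2}$. Hence, for
$X\ne0$,
$$B_{\mu^{-m/2}}(X,X)=\frac{m(m-2)}4\int_{S^{m-1}}
\frac{|X(\lambda)|^2}{|y(\lambda)|^{m+2}}\,d\lambda>0 .$$
By Lemma~\ref{hess}, $g_H$ is a Riemannian metric on $M$. So $M$ is of negative
type.

The metric $B_{\mu^{-m/2}}$ is HKT, and $e$ is a special homothety of type
$(-m,-2)$ in the sense of \cite{PS}. By the quotient theorem of
\cite[Section 4]{PS}, the quotient of $\{\mu=1\}$ by $Sp(1)$ is QKT. Its metric
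is a constant multiple of $g_H$.

The torsion 1-form of this metric on $M_0$ is invariant under
$SL(m,{\bf R})\times Sp(1)$. The isotropy representation is the quotient of
$Hom({\rm Im}\,{\bf H},{\bf H})$, respectively $End({\bf H})$, by the vertical
space, with $SO(m)$ acting by conjugation. In both of these spaces the only
invariant vectors are the multiples of the inclusion, and these are vertical. So
the metric is balanced. By homogeneity its volume form is a constant multiple of
the one defined by $\mu$. Thus $g_H$ satisfies (\ref{ein}) with $k=-4n$.

The right action of $Sp(1)$ descends to $M$ and gives non-zero holomorphic
vector fields on $Z$. By Theorem~\ref{main}, $M$ has no compatible QK metric of
negative scalar curvature. The first assertion of Lemma~\ref{uniq} excludes
non-negative scalar curvature. \QED

\begin{thebibliography}{99}
\small
\bibitem{AM} D.V. Alekseevsky, S. Marchiafava, {\it Quaternionic structures on a
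manifold and subordinated structures}, Ann. Mat. Pura Appl. 171 (1996).
\bibitem{Al} S. Alesker, {\it Pluripotential theory on quaternionic manifolds},
J. Geom. Phys. 62 (2012).
\bibitem{AV} S. Alesker, M. Verbitsky, {\it Quaternionic Monge--Amp\`ere
equation and Calabi problem for HKT-manifolds}, Israel J. Math. 176 (2010).
\bibitem{Bo} A. Borel, {\it Compact Clifford--Klein forms of symmetric spaces},
Topology 2 (1963).
\bibitem{Br} L. Bruasse, {\it Harder--Narasimhan filtration on non K\"ahler
manifolds}, Internat. J. Math. 12 (2001).
\bibitem{CH} V. Cort\'es, K. Hasegawa, {\it The
quaternionic/hypercomplex-correspondence}, arXiv:1904.06056.
\bibitem{GV} G. Grantcharov, M. Verbitsky, {\it Calibrations in hyper-K\"ahler
geometry}, Commun. Contemp. Math. 15 (2013).
\bibitem{Hi} N. Hitchin, {\it Manifolds with holonomy $U^*(2m)$}, Rev. Mat.
Complut. 27 (2014).
\bibitem{Ho} R. Horan, {\it A rigidity theorem for quaternionic-K\"ahler
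manifolds}, Differential Geom. Appl. 6 (1996).
\bibitem{HOP} P.S. Howe, A. Opfermann, G. Papadopoulos, {\it Twistor spaces for
QKT manifolds}, Comm. Math. Phys. 197 (1998).
\bibitem{HLW} Z. Hu, K. Liu, X. Wan, {\it Transverse rational curves and the
LeBrun--Salamon conjecture}, arXiv:2610.10410.
\bibitem{Iv} S. Ivanov, {\it Geometry of quaternionic K\"ahler connections with
torsion}, J. Geom. Phys. 41 (2002).
\bibitem{IM} S. Ivanov, I. Minchev, {\it Quaternionic K\"ahler and hyperK\"ahler
manifolds with torsion and twistor spaces}, arXiv:math/0112157.
\bibitem{L} C. LeBrun, {\it Quaternionic-K\"ahler manifolds and conformal
geometry}, Math. Ann. 284 (1989).
\bibitem{LZZ} C. Li, C. Zhang, X. Zhang, {\it Mean curvature positivity and
rational connectedness}, arXiv:2112.00488.
\bibitem{LT} M. L\"ubke, A. Teleman, {\it The Kobayashi--Hitchin
correspondence}, World Scientific, 1995.
\bibitem{Ma} \'O. Maci\'a, {\it A nearly quaternionic structure on $SU(3)$},
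arXiv:0908.4183.
\bibitem{Mi} Y. Miyaoka, {\it Deformations of a morphism along a foliation and
applications}, Proc. Sympos. Pure Math. 46 (1987).
\bibitem{NZ} Y. Nie, X. Zhang, {\it Semistable Higgs bundles over compact
Gauduchon manifolds}, J. Geom. Anal. 28 (2018).
\bibitem{OA} OpenAI, {\it Contact Fano manifolds and the LeBrun--Salamon
conjecture}, preprint, 2026, github.com/openai/math.
\bibitem{PPS} H. Pedersen, Y.S. Poon, A. Swann, {\it Hypercomplex structures
associated to quaternionic manifolds}, Differential Geom. Appl. 9 (1998).
\bibitem{PS} Y.S. Poon, A. Swann, {\it Superconformal symmetry and hyperK\"ahler
manifolds with torsion}, arXiv:math/0111276.
\bibitem{S1} S. Salamon, {\it Quaternionic K\"ahler manifolds}, Invent. Math. 67
(1982).
\bibitem{S2} S. Salamon, {\it Differential geometry of quaternionic manifolds},
Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
\bibitem{SS} P. Schwahn, U. Semmelmann, {\it Einstein metrics, their moduli
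spaces and stability}, arXiv:2507.18463.
\bibitem{Sw} A. Swann, {\it HyperK\"ahler and quaternionic K\"ahler geometry},
Math. Ann. 289 (1991).
\bibitem{V1} M. Verbitsky, {\it Hyperholomorphic bundles over a hyperk\"ahler
manifold}, J. Algebraic Geom. 5 (1996).
\bibitem{V2} M. Verbitsky, {\it Balanced HKT metrics and strong HKT metrics on
hypercomplex manifolds}, Math. Res. Lett. 16 (2009).
\end{thebibliography}
\end{document}
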